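\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\capa}{\mathsf{cap}}
\newcommand{\E}{\mathbb{E}}

\title{The Approximability of Routing Symmetric Demands\\ in General Directed Graphs with Constant Congestion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the node-disjoint paths problem with symmetric demands, a pair of terminals in a directed graph is routed by connecting it in both directions. Polylogarithmic approximations with constant congestion are known for planar graphs [Chekuri, Ene and Pilipczuk 2016] and for minor-free graphs [Carpenter, Salmasi and Sidiropoulos 2017].

We determine the exponent of the best approximation ratio on arbitrary directed graphs. For every $\varepsilon>0$ we give a $(\log n)^{1+\varepsilon}$-approximation with congestion $O(1/\varepsilon^2)$. We also show that no constant congestion allows a $(\log n)^{1-\varepsilon}$-approximation, unless NP has randomized quasi-polynomial time algorithms. Both bounds hold unconditionally for the integrality gap of the multicommodity flow relaxation.
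\end{abstract}

\section{Introduction}

The node-disjoint paths problem asks us to connect as many given pairs of terminals as possible by disjoint paths. In undirected graphs, allowing constant congestion leads to polylogarithmic approximations \cite{Chu,CL,CE13}. In directed graphs it does not: with congestion $c$ the problem remains hard to approximate within $n^{\Omega(1/c)}$ \cite{CGKT}.

Chekuri and Ene \cite{CE15} proposed symmetric demands as a tractable directed case. Here routing a pair $(s,t)$ requires a path from $s$ to $t$ and a path from $t$ to $s$, and the resulting problem is called Sym-Dir-NDP. They gave a polylogarithmic approximation with constant congestion for its all-or-nothing flow relaxation. For integral routing, Chekuri, Ene and Pilipczuk \cite{CEP} obtained such an approximation in planar graphs. Carpenter, Salmasi and Sidiropoulos \cite{CSS} extended it to minor-free graphs. The question behind these works is how well the problem can be approximated in general directed graphs.

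Both integral algorithms route through a crossbar of concentric cycles, which they find in a planar part of the graph. In general graphs, large directed treewidth is now known to force constant congestion brambles \cite{MPRS} and cylindrical grids \cite{CILNS,FP} of polynomial size. These structures lose a polynomial factor, so they do not yield a polylogarithmic approximation.

On the hardness side, the problem inherits the undirected lower bounds. These are roughly $(\log n)^{1/(c+1)}$ for congestion $c$ \cite{ACGKTZ}, and $(\log\log n)^{1-\varepsilon}$ for minimizing the congestion needed to route all pairs \cite{AZ}. The first exponent tends to zero as $c$ grows.

\subsection{Our contribution}

We show that the correct exponent for symmetric demands is $1$. Let $\LP$ be the value of the multicommodity flow relaxation.

\begin{theorem}\label{thm:main}
There is a constant $q_0$ such that the following holds for $q_0\le q\le\log n$. Given an instance of Sym-Dir-NDP on an arbitrary $n$-vertex directed graph, a randomized polynomial time algorithm routes, with high probability,
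\[
\Omega\left(\frac{\LP}{q^2\log n\log\log n}\right)\ \text{pairs with congestion}\ O\left(\Big(\frac{\log\log n}{\log q}\Big)^2\right).
\]
In particular, for fixed $0<\varepsilon\le 1$ there is a $(\log n)^{1+\varepsilon}$-approximation with congestion $O(1/\varepsilon^2)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item For $1\le c\le\sqrt{\log n}$ there are $n$-vertex instances in which the relaxation routes all pairs, while congestion $c$ allows only an $O(c^2\log\log n/\log n)$ fraction of them to be routed.
\item Fix $0\le\gamma<1/2$ and $0<\varepsilon<1-2\gamma$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{\mathrm{polylog}\,n})$, there is no $(\log n)^{1-2\gamma-\varepsilon}$-approximation with congestion $O((\log n)^\gamma)$. This holds even when all pairs can be routed disjointly.
\end{enumerate}
\end{theorem}

It follows that congestion minimization with symmetric demands has integrality gap $\Omega(\sqrt{\log n/\log\log n})$ and is hard to approximate within $(\log n)^{1/2-\varepsilon}$. The constant in the congestion of Theorem \ref{thm:main} is large, and we do not determine the ratio for a particular small congestion.

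The algorithm has three steps.
\begin{enumerate}
\item Sample closed walks from a fractional solution and split them into well-connected clusters, losing a constant factor.
\item In each cluster build a crossbar, which is a highly edge-connected network on small switches that we call stations.
\item Route pairs one at a time, each inside a fresh sparse sample of the crossbar.
\end{enumerate}
The paths in this scheme may be very long, but we arrange that each random choice affects only polylogarithmically many capacity constraints. Polylogarithmic overheads then increase only the congestion, by a constant factor. The approximation ratio pays a single logarithm, for the length of a typical route.

Step 1 is a variant of well-linked decomposition \cite{CKS}. Random sampling of a highly connected network was used for routing by Rao and Zhou \cite{RZ}, and creating such a network by clustering goes back to Andrews \cite{And} and Chuzhoy \cite{Chu}. We compare nearby vertices using exponential clocks, as in \cite{BNS,MPX}. Our bound on route lengths imitates the Herbst argument from concentration of measure. The lower bound places the directed instances of \cite{CGKT} on the vertices of a graph of high girth. Girth plays a similar role in \cite{ACGKTZ} and in the hardness of cycle packing \cite{FS}.

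\subsection{Organization}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:alg} states the crossbar theorem and derives Theorem \ref{thm:main}. Section \ref{sec:crossbar} builds the crossbar, and Section \ref{sec:routing} routes through it. Section \ref{sec:lower} proves Theorem \ref{thm:lower}. Appendix \ref{sec:missing} contains the proof of Lemma \ref{lem:channels}.

\section{Notation and Preliminaries}\label{sec:prelim}

\paragraph{The relaxation.}
The \emph{congestion} of a routing is the largest number of routed pairs whose paths use a common vertex. The relaxation sends $x_i$ units of flow from $s_i$ to $t_i$ and $x_i$ units back, with at most one unit in total entering each vertex. It maximizes $\sum_i x_i$. A routing with congestion $1$ has at most $2\LP$ pairs. We assume that $n$ is large and that some pair can be routed, so $\LP\ge1/2$.

\paragraph{Parameters.}
Let $N=\lceil\log n\rceil$ and $\rho=\log n\log\log n$. Let $\omega=N^{C_0}$ for a large absolute constant $C_0$. The notation $\tilde O$ hides powers of $\log n$ whose exponents do not depend on $C_0$. The word \emph{few} means at most $\omega^{O(1)}$. High probability means $1-n^{-C}$ for a constant $C$ as large as we need.

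\paragraph{Balanced graphs.}
A \emph{directed cut} is the set of arcs leaving a nonempty proper subset of the nodes. A \emph{cut} contains the arcs in both directions. A digraph is \emph{balanced} if the two directions of every cut have sizes within a constant factor. By Hoffman's theorem, a balanced digraph has a circulation with all values in $[1,O(1)]$.

A connected graph on $n'$ nodes has $O(n'^{2t})$ cuts of size at most $t$ times the minimum \cite{Kar}. Suppose that each cut of size $j$ has a bad event of probability $e^{-\Omega(aj)}$, that $n'=n^{O(1)}$, and that $a$ times the minimum cut is at least $\log^2n$. Then with high probability no bad event occurs. We refer to this as \emph{cut counting}.

\paragraph{Exponential clocks.}
We write $\|\cdot\|$ for the $\ell_1$ norm and $\TV$ for total variation distance. Give each element $o$ of a finite set an independent exponential variable $E_o$ of mean $1$. The \emph{label} of a positive vector $f$ is the element $o$ minimizing $E_o/f(o)$. It has distribution $f/\|f\|$.

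\begin{lemma}\label{lem:clocks}
The labels of $f_1,\dots,f_r$ all agree with probability at least $\|\min_if_i\|/\|\max_if_i\|$. If $f\ge e^{-a}f'$, then the labels of $f$ and $f'$ differ with probability at most $a+\ln\|f\|-\ln\|f'\|$.
\end{lemma}
\begin{proof}
All labels equal $o$ with probability $1/\sum_{o'}\max_i(f_i(o')/f_i(o))$, which is at least $\min_if_i(o)/\|\max_if_i\|$. Sum over $o$. For the second claim, apply the first to $f$ and $e^{-a}f'$.
\end{proof}

\paragraph{Known results.}
We use the following facts.
\begin{itemize}
\item \emph{Feedback sets} \cite{Sey,ENSS}. If nonnegative edge weights of total $t$ give every directed cycle weight at least $1$, then one can find $O(t\log^2(t+2))$ edges meeting all directed cycles.
\item \emph{Splitting off} \cite{Fra,Jac}. Any vertex of an Eulerian digraph can be completely split off while preserving the edge-connectivities between all other vertices.
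\item \emph{Low-diameter partitions} \cite{MPX}. An $n$-vertex undirected graph of total edge length $t$ can be partitioned into parts of diameter at most $\tau$ by cutting $O(t\log n/\tau)$ edges.
\item \emph{Limited dependence} \cite{GLSS}. Consider indicators that are functions of independent variables, each variable influencing at most $r$ of them. Their sum satisfies the Chernoff bounds with the exponent divided by $r$.
\item \emph{Local lemma} \cite{MT,HSS}. Suppose each bad event has probability at most $p$ and shares variables with at most $d$ others, where $ep(d+1)\le1$. The Moser--Tardos algorithm avoids all bad events. It increases the probability of any other event, sharing variables with $j$ bad events, by a factor of at most $(1-ep)^{-j}$.
\item \emph{Representative cuts} \cite{Rac,HHR}. In an undirected graph on $n'$ nodes one can find $O(n')$ cuts with the following property. An edge set containing at most a $\phi$ fraction of each of them contains at most an $O(\phi\log^3n')$ fraction of every cut.
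\end{itemize}

\section{The Algorithm for General Graphs}\label{sec:alg}

A \emph{wire} of the pair $(s_i,t_i)$ is a closed walk consisting of an $s_i$--$t_i$ path and a $t_i$--$s_i$ path. Its two \emph{terminals} are $s_i$ and $t_i$. We first prove that the routing exists, and treat the running time in Section \ref{sec:time}.

\begin{lemma}\label{lem:clusters}
There is a multiset of at least $N\cdot\LP/2$ wires, with every vertex on $O(N)$ of them, partitioned into mutually vertex-disjoint \emph{clusters} with the following property. Suppose that $k_0$ wires are deleted from a cluster of $k$ wires, and the rest are split into mutually vertex-disjoint groups of sizes $k_1,k_2,\dots$. Then
\begin{equation}\label{eq:cluster}
\sum_{j\ge1}k_j\ln(k/k_j)\le4k_0\ln n.
\end{equation}
\end{lemma}
\begin{proof}
Decompose the fractional solution into wires, and sample $\lceil N\cdot\LP\rceil\le n^2$ of them independently in proportion to their weights. With high probability every vertex is on $O(N)$ samples. Among all families of mutually vertex-disjoint sets $\mathcal C$ of sampled wires, choose one maximizing
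\[
\sum_{\mathcal C}|\mathcal C|\Big(1-\frac{\ln|\mathcal C|}{4\ln n}\Big).
\]
Comparing with the single set of all samples shows that at least half of them are kept. Comparing with the family in which one cluster is replaced by its groups gives \eqref{eq:cluster}.
\end{proof}

By \eqref{eq:cluster} with $k_0=0$, the union of the wires of a cluster is connected. We treat each cluster separately. The next theorem is our main technical result, and it is proved in Section \ref{sec:crossbar}. Its \emph{channels} are abstract capacity constraints that stand in for the vertices.

\begin{theorem}\label{thm:crossbar}
Every cluster has a \emph{crossbar}, which is a digraph of polynomial size as follows. Its nodes are \emph{ports}, which are vertices of the cluster, and \emph{stations}. Its arcs are \emph{local} or \emph{express}, and the express arcs form a multigraph $H$ on the stations. Each vertex of the cluster is assigned $O(1)$ channels, and each arc \emph{owns} some channels.
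\begin{enumerate}
\item Each arc owns few channels, and each channel is owned by $O(N)$ arcs. A closed walk of the crossbar through two ports yields a closed walk of the cluster through them, in which every vertex is assigned a channel owned by an arc of the first walk.
\item $H$ is balanced, and each of its directed cuts has at least $\sqrt\omega$ arcs.
\item All terminals are ports, and any two wires that meet share a port. Each local arc belongs to one wire. The local arcs of a wire $w$ include a closed trail through all its ports.
\item Each wire $w$ is \emph{short} or \emph{long}. If it is short, this trail has few arcs. If it is long, there is a weakly connected subgraph $H_w$ of $H$ such that every port of $w$ lies on a trail of few local arcs of $w$ that starts and ends in $H_w$. The subgraphs $H_w$ are arc-disjoint.
\end{enumerate}
\end{theorem}

The following lemma is proved in Section \ref{sec:routing}.

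\begin{lemma}\label{lem:route}
Given the crossbar of a cluster of $k$ wires, one can route $\Omega(k/(q^2N\rho))$ distinct pairs in expectation, inside the cluster, with congestion $O((\log\log n/\log q)^2)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:crossbar} and Lemma \ref{lem:route} to each cluster of Lemma \ref{lem:clusters}. The clusters are vertex-disjoint, so they serve different pairs and their congestions do not add. The expected number of routed pairs is $\Omega(\LP/(q^2\rho))$. Section \ref{sec:time} gives the polynomial time implementation. For the last claim take $q=(\log n)^{\varepsilon/3}$.
\end{proof}

\section{The Crossbar Construction}\label{sec:crossbar}

Fix a cluster. Let $G_0=(V,E)$ be the union of its wires, with a separate copy of an edge for each use. This multigraph is Eulerian and strongly connected, and its maximum degree is $\Delta=O(N)$. Let $\delta(S)$ be the number of edges with exactly one end in $S$. Set
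\[
\lambda=\omega^6,\qquad \nu_0=2\lambda^8,\qquad \tau=\omega^{-2},\qquad W=\omega^3\nu_0,\qquad L=\omega^5\nu_0,\qquad Z=\omega^6\nu_0 .
\]

\subsection{Ports and channels}

Let $b(S)$ be $\delta(S)$ plus the number of terminals in $S$, counted with multiplicity over the wires. Partition $V$ into the smallest possible number of weakly connected \emph{regions} $R$ with $b(R)\le\lambda^2$. Such a partition exists because single vertices qualify.

Cut every wire at its terminals, and remove its edges between different regions. We call the resulting paths \emph{traversals}. A region contains at most $\lambda^2$ of them. The \emph{ports} are the ends of all traversals, together with one common vertex for every two traversals that meet. Thus a region has at most $\lambda^4$ ports, all terminals are ports, and wires that meet share a port.

Let $\nu(S)$ be the number of ports in $S$. A \emph{hop} is a path between two ports with no port in its interior. A hop is either a single edge between two regions or lies in one region.

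\begin{lemma}\label{lem:iso}
If $\delta(S)\le\lambda$, then $S$ or $V\setminus S$ contains at most $\nu_0$ ports.
\end{lemma}
\begin{proof}
At most $\lambda$ wires meet both sides. By \eqref{eq:cluster}, one side, say $S$, contains at most $6\lambda\ln n$ whole wires. Hence $b(S)\le\lambda^2$.

At most $\lambda$ regions meet both sides. For each such region $R$ in turn, use the inequality
\[
b(R\setminus S)+b(S\setminus R)\le b(R)+b(S)
\]
to replace $R$ by $R\setminus S$, or $S$ by $S\setminus R$, without increasing $b$. The regions that met the original $S$ are now replaced by at most $\lambda+1$ disjoint sets with $b\le\lambda^2$. Each has at most $\lambda^2$ components, and these components are valid regions. By minimality, $S$ met at most $(\lambda+1)\lambda^2$ regions.
\end{proof}

A hop can contain many vertices. The next lemma replaces all the vertex capacities of a region by few constraints.

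\begin{lemma}\label{lem:channels}
Consider $M$ unit flows, each between two vertices of a digraph on at most $n$ vertices, with total flow at most $U\ge1$ entering each vertex. In randomized polynomial time one can find $(M\log n)^{O(1)}$ channels, assign $O(1)$ of them to each vertex, and find for each flow a random path with the same ends, together with a set of channels that the path \emph{uses}, such that:
\begin{enumerate}
\item every vertex entered by a path is assigned a channel that the path uses;
\item the expected number of paths using any one channel is $O(U)$.
\end{enumerate}
\end{lemma}

If $\nu(V)\le2Z$, every wire has few hops. In this case we create no stations, declare all wires short, and go directly to the paragraph on channels in Section \ref{sec:assemble}. Until then assume $\nu(V)>2Z$.

\subsection{Stations}

A \emph{class} is a set $A$ of between $Z$ and $2Z$ ports, together with a random path from each $u\in A$ to a port. We call these the \emph{class paths}. Each must have at most $W$ hops, and the distributions $\pi_u$ of their last vertices must satisfy $\TV(\pi_u,\pi_{u'})\le\tau$ for all $u,u'\in A$. The \emph{load} of a family of random or weighted paths on an edge is their expected total use of that edge.

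\begin{lemma}\label{lem:classes}
Every $S\subseteq V$ contains disjoint classes that cover all but $(\nu(S)+W\delta(S))/100$ of its ports, and whose class paths have load at most $W$ on every edge.
\end{lemma}
\begin{proof}
Assume $\nu(S)>0$. We first find a distribution $\pi_v$ on ports for every $v\in S$, such that
\begin{equation}\label{eq:tv}
\sum_{uv\in E(G_0[S])}\TV(\pi_u,\pi_v)=\tilde O\big(\nu(S)/W+\delta(S)\big).
\end{equation}
For each port $u\in S$ we also require a random path of at most $W$ hops from $u$ to a port distributed as $\pi_u$, with total load at most $W$. All these conditions are convex. By the minimax theorem, we may fix prices $z\ge0$ on $E$ with total $\nu(S)$, and replace the load condition by the condition that every path has price at most $W$.

Give an edge $e$ length $\ell(e)=z(e)+1$ if it enters a port, and $\ell(e)=z(e)$ otherwise. Let $d$ be the resulting distance. For a vertex $v$ and a port $o$, put $f_v(o)=n^{-3d(v,o)/W}$. Condition on all clocks lying in $[n^{-2},n]$, which has probability at least $1/2$. Let $\pi_v$ be the conditional distribution of the label of $f_v$. If $u$ is a port, then $f_u(u)=1$, so its label is within distance $W$ of $u$. A shortest path to the label has at most $W$ hops and price at most $W$.

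For an edge $uv$ we have $f_u\ge n^{-3\ell(uv)/W}f_v$. Lemma \ref{lem:clocks} gives
\[
\TV(\pi_u,\pi_v)\le2\big(3\ell(uv)\ln n/W+\ln\|f_u\|-\ln\|f_v\|\big).
\]
Sum this over all hops of wires that meet $S$. Their total length is $O(\Delta\nu(S)+\delta(S))$. They form whole wires and at most $\delta(S)$ walks between ports. The logarithms telescope, and $1\le\|f_u\|\le n$ at every port. This proves \eqref{eq:tv}.

Now give each edge $uv$ of $G_0[S]$ the undirected length $\TV(\pi_u,\pi_v)$, and partition $S$ into parts $X$ of diameter at most $\tau$. By \eqref{eq:tv} we can ensure
\[
\sum_X\delta(X)=\tilde O\Big(\frac{\nu(S)+W\delta(S)}{\tau W}\Big).
\]
Split each part with at least $Z$ ports into classes. Every other part satisfies $\nu(X)\le\nu_0\delta(X)$. This follows from $Z=\lambda\nu_0$ if $\delta(X)>\lambda$, and from Lemma \ref{lem:iso} and $\delta(X)\ge1$ otherwise. Since $\nu_0/(\tau W)=1/\omega$, the number of uncovered ports is as claimed.
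\end{proof}

\begin{lemma}\label{lem:dense}
There is a family of classes, with each port in $O(\log n)$ of them, whose class paths have load at most $W_1$, where $W\le W_1=O(W\log n)$. Moreover, if $m(S)=\sum_A|A\cap S|$, then $\nu(S)\le4m(S)+W\delta(S)$ for every $S\subseteq V$.
\end{lemma}
\begin{proof}
We add classes in rounds. Let $g_t(S)=\nu(S)-4m(S)-W\delta(S)$ after $t$ rounds. This function is supermodular, and $S_0=V$ maximizes $g_0$. Given a maximizer $S_t$ with $g_t(S_t)>0$, add the classes that Lemma \ref{lem:classes} gives for $S_t$. They miss at most $\nu(S_t)/50$ of its ports.

The new classes lie in $S_t$. So for every $S$,
\[
g_{t+1}(S\cap S_t)-g_{t+1}(S)\ge g_{t+1}(S_t)-g_{t+1}(S\cup S_t)=g_t(S_t)-g_t(S\cup S_t)\ge0.
\]
Hence $g_{t+1}$ has a maximizer $S_{t+1}\subseteq S_t$. If its value is positive, then three quarters of its ports are uncovered, and so $\nu(S_{t+1})\le\nu(S_t)/30$. After $O(\log n)$ rounds we have $g_t\le0$ everywhere.
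\end{proof}

Each class $A$ of this family becomes a \emph{station}. Let $\pi_A$ be the average of its distributions $\pi_u$. A member $u\in A$ and a port $z$ are \emph{compatible} at $A$ if $\pi_u(z)\ge\pi_A(z)/2$. The ports incompatible with a given $u$ have $\pi_A$-measure at most $2\tau$. Call a port in the support of $\pi_A$ an \emph{exit} of $A$ if it is incompatible with at most $8\tau|A|$ members. By Markov's inequality the exits have $\pi_A$-measure at least $3/4$. Hence they have $\pi_u$-measure at least $1/2$ for every $u\in A$.

Add the stations to $G_0$ as new nodes, to obtain a network $G^+$ with the following capacities $\capa$.
\begin{itemize}
\item An edge from $u\in A$ to the station $A$ has capacity $\pi_u(\text{exits of }A)$.
\item An edge from $A$ to an exit $z$ has capacity $|A|\pi_A(z)$.
\item An edge of $G_0$ has capacity $2W_1$ minus the load of the class paths that end at exits. This lies in $[W_1,2W_1]$.
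\end{itemize}
The vector $\capa$ is a circulation, because it arises from a multiple of $G_0$ by diverting paths through stations.

\begin{lemma}\label{lem:ramps}
Every port has a random \emph{on-ramp}, a path in $G^+$ from the port to a station, and a random \emph{off-ramp}, a path from a station to the port. They have few hops and no interior stations, and their total load is at most $200\,\capa$.
\end{lemma}
\begin{proof}
Let $m^+(S)$ be the capacity from $S\subseteq V$ to the stations, and let $m^-(S)$ be the capacity from the stations to $S$. Then $m^+(S)\ge m(S)/2$ and $m^-(S)\ge m^+(S)-W_1\delta(S)$. By Lemma \ref{lem:dense},
\begin{equation}\label{eq:dense}
\nu(S)\le8m^\pm(S)+9W_1\delta(S).
\end{equation}
We construct on-ramps with load at most $100\,\capa$. The off-ramps are obtained by reversing all edges.

Merge the stations into a sink and let every port supply one unit. Use capacities $100\,\capa$. An edge costs $1$ if it enters a port, and $0$ otherwise. In addition, a port may discard flow at cost $h=\lceil C\Delta W_1\ln n\rceil$ per unit, for a large constant $C$. Take a minimum cost flow and optimal dual potentials $p$, with value $0$ at the sink. An edge $uv$ with positive flow has $p(u)-p(v)$ at least its cost, and an unsaturated edge has $p(u)-p(v)$ at most its cost. Every port has $p\le h$, with equality if it discards flow. So all flow paths have at most $h$ hops, and it remains to show that nothing is discarded.

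Suppose otherwise. Then the sets $S_t=\{v:p(v)>t\}$ contain a port for $0\le t<h$. By the choice of $h$, some integer $1\le t<h$ satisfies
\[
\nu(S_{t-1})-\nu(S_t)\le\frac{\nu(S_t)}{100\Delta W_1}.
\]
No flow enters $S_t$, so at most $\nu(S_t)$ units leave it. Its edges to the sink are saturated, so $m^+(S_t)\le\nu(S_t)/100$. At most $\nu(S_t)/(100W_1)$ saturated edges of $G_0$ leave it. An unsaturated edge leaving it ends at a port of $S_{t-1}\setminus S_t$, so there are at most $\nu(S_t)/(100W_1)$ of these as well. Since $G_0$ is Eulerian, $W_1\delta(S_t)\le4\nu(S_t)/100$. This contradicts \eqref{eq:dense}.
\end{proof}

\subsection{Links between stations}

A \emph{link} is a walk in $G^+$ between stations with no interior station. We also regard it as an arc between its ends. A \emph{loop} at a port is the random link formed by its off-ramp followed by its on-ramp. Its two ends may be different stations.

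\begin{lemma}\label{lem:links}
There is a weighting $F$ of links with few hops that is Eulerian on the stations, gives every directed cut weight at least $\omega/8$, and has load $O(\Delta/L)\,\capa$. For each visit of a wire to a port, it contains a loop at that port with total weight $1/L$.
\end{lemma}
\begin{proof}
Consider a cut of $G^+$ that separates two stations and induces a partition $(S,V\setminus S)$. If $\delta(S)>\lambda$, its capacity is at least $\lambda W_1\ge Z$. Otherwise one side has at most $\nu_0$ ports, and a station on that side contributes at least $(Z-\nu_0)/2\ge Z/4$. Split off all vertices of $V$ and divide by $L$. This gives an Eulerian weighting of links with load at most $\capa/L$, in which every cut has weight at least $\omega/4$.

We use the following observation. If a weighting has load vector $a\le\gamma\,\capa$, then $\gamma\,\capa-a$ is nonnegative and conserved on $V$. Decomposing it into links and discarding cycles gives a \emph{completion}. This is a weighting with load at most $\gamma\,\capa$ and the opposite imbalance at every station.

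Let $F_0$ consist of the links from splitting off and a completion of the required loops. Its load is at most $\gamma_0\,\capa$, where $\gamma_0=O(\Delta/L)$. Its links may have many hops, so we shorten them.

Suppose $F_j$ has load at most $\gamma_j\,\capa$. Cut each of its links at every $L$-th port, with a uniformly random offset. At each cut, extend the earlier piece by an on-ramp and the later piece by an off-ramp. Also add the loop made of these same two ramps. Let $F_j'$ be the expected resulting weighting. Each link has become a weakly connected chain of links with few hops, so no cut has lost weight.

The capacity entering a port is $O(\Delta W_1)$. So the weight of the cuts made at a port is $O(\gamma_j\Delta W_1/L)\le\gamma_j/800$. The load and imbalance of $F_j'$ are those of $F_j$ plus twice those of the added loops. These doubled loops have load at most $\gamma_j\capa/2$. Let $F_{j+1}$ be their completion, with $\gamma_{j+1}=\gamma_j/2$.

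Finally, let $F$ be the required loops plus $\sum_jF_j'$. The imbalances telescope and the loads form a geometric series. Every cut has weight at least $\omega/4$, half of it in each direction.
\end{proof}

\subsection{Assembling the crossbar}\label{sec:assemble}

\begin{proof}[Proof of Theorem \ref{thm:crossbar}]
All the claims about random choices below hold with high probability.

\emph{Sampling links.}
Let $H_0$ be a Poisson sample of links with intensity $F$. By cut counting, each directed cut of $H_0$ is within a factor $2$ of its weight in $F$. Every station has few incident links.

Two distinct links \emph{conflict} if one enters a station from $u$, the other leaves that station to $z$, and $u,z$ are incompatible there. By the definition of exits, the links that conflict with a given link have intensity $O(\Delta\tau Z/L)\le1$. So each link of $H_0$ has $O(\log n)$ conflicts.

Mark each link with probability $1/\log^2n$. Let $H_1$ consist of the marked links that conflict with no marked link. Each link survives with probability at least $1/(2\log^2n)$, and each mark influences $O(\log n)$ links. By the bound for limited dependence and cut counting, every directed cut of $H_1$ has $\Theta(1/\log^2n)$ times its weight in $F$. Hence $H_1$ is balanced, with directed cuts of size at least $\sqrt\omega$. By the same tail bounds, any $\omega L$ consecutive port visits of a wire include one whose loop is in $H_1$.

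Consider an ordered pair of distinct, non-conflicting links of $H_0$, the first entering a station from $u$ and the second leaving it to $z$. Sample for this pair an independent \emph{bridge}, which is the class path of $u$ conditioned to end at $z$. Since $\pi_A(z)\le2\pi_u(z)$, the expected load of all bridges on an edge is
\[
O\big((\Delta/L)^2\,Z\,W_1\big)=\tilde O(1/\omega).
\]

\emph{Channels.}
Taking expectations over the choices above, the wires, links and bridges enter each vertex $O(N)$ times. Fix a region. The hops that end in it have few possible pairs of ends, say $M_0$. For a pair with expected number of hops $\mu>0$, take $\lceil M_0\mu\rceil$ copies of the average unit flow of these hops. Apply Lemma \ref{lem:channels} with $U=O(M_0N)$, in the digraph of edges whose heads lie in the region. The resulting channels do not depend on the sample.

Replace each hop of a wire, link or bridge independently by the random path of a random copy for its pair of ends. Each hop now uses few channels. Each channel is used by $O(N)$ hops in expectation, and hence by $O(N)$ hops of wires and $O(N)$ links.

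Regard the bridges that use a given channel as edges of a graph on the links. Their expected number is some $\mu=O(N)$. Because $H_0$ is a Poisson sample, the expected number of matchings of size $r$ is at most $\mu^r/r!$. So a maximal matching has $O(N)$ edges.

A hop of a wire owns the channels that it uses. A link owns a channel if it uses it or is covered by this maximal matching. Every channel used by a bridge is then owned by one of its two links. Each channel has $O(N)$ owners, and each owner has few channels.

\emph{Arcs.}
The hops of a wire are local arcs of that wire. A wire is long if it has at least $\omega L$ port visits. Let $v_1,v_2,\dots$ be the positions of its loops in $H_1$, in cyclic order, and let the loop at $v_i$ run from station $a_i$ to station $b_i$. The ramps $a_i\to v_i$ and $v_i\to b_i$ are also local arcs of the wire.

The express arcs are the links of $H_1$, together with an arc from $a_i$ to $b_{i+1}$ for each long wire and each $i$. The latter follows the off-ramp to $v_i$, the wire to $v_{i+1}$, and the on-ramp. An arc owns the channels owned by the hops and links from which it is made. Each hop or link contributes to $O(1)$ arcs.

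For a long wire $w$, let $H_w$ consist of its arcs $a_ib_i$ and $a_ib_{i+1}$. Properties 3 and 4 follow. Reversing the loops makes $H_w$ a closed walk. So the added arcs change the imbalance of a cut by at most the size of that cut in $H_1$, and Property 2 follows.

For Property 1, expand a walk of the crossbar into hops, ramps and links. If the end of a link is immediately followed by the start of that same link, delete the resulting closed subwalk. Every other passage through a station is between two distinct links of $H_1$. These do not conflict, so we can replace the passage by their bridge.
\end{proof}

\section{Routing Through the Crossbar}\label{sec:routing}

Fix a cluster of $k$ wires and its crossbar. A \emph{trip} is a wire together with a closed walk of the crossbar through its two terminals.

\subsection{Fractional routing}

\begin{lemma}\label{lem:frac}
Let $R\subseteq H$ contain a $\Theta(\eta)$ fraction of every directed cut of $H$. There is a random trip that uses few local arcs, and express arcs only from $R$, such that
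\begin{itemize}
\item each wire is chosen with probability at most $2/k$;
\item each local arc is used with probability $O(\rho/k)$;
\item each arc of $R$ is used with probability $O(\rho/(\eta k))$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $y\ge0$ be lengths with $y(\text{local arcs})+y(R)/\eta=k$. By the minimax theorem, it suffices to show that half of the wires have a trip of length $O(\rho)$ with few local arcs.

Let $h$ be the bound on the trails in Property 4, and add $1/h$ to the length of every local arc. Let $d$ be the resulting distance, using local arcs and $R$. A trip of length $O(\rho)$ now has $O(\rho h)$ local arcs, which is few. If no wire is long we ignore the stations. All distances are then finite.

Let $O$ be the multiset of the $2k$ terminals. For $0<\beta\le1$ define
\[
\Psi(\beta)=\min\big(\E\,d(u,o)+I(u;o)/\beta\big).
\]
The minimum is over joint distributions of $(u,o)$ with both marginals uniform on $O$, and $I$ is mutual information. By Lagrange multipliers, the minimizer has the form $a(u)b(o)e^{-\beta d(u,o)}$ with $a,b>0$. Let $I_\beta$ be its mutual information. We claim that
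\begin{equation}\label{eq:info}
I_\beta=O(\beta\log n).
\end{equation}

For each node $v$ put $f_v(o)=b(o)e^{-\beta d(v,o)}$, and label all nodes using the same clocks. Define
\[
D(u,v)=\TV\big(f_u/\|f_u\|,\,f_v/\|f_v\|\big)+\big|\ln\|f_u\|-\ln\|f_v\|\big|.
\]
For an arc $uv$ of $R$, let $g(uv)=\beta y(uv)+\ln\|f_u\|-\ln\|f_v\|$. Lemma \ref{lem:clocks} gives $g(uv)\ge0$ and $D(u,v)\le2g(uv)+\beta y(uv)$. Sum $g$ against a circulation on $R$ with values in $[1,O(1)]$. The logarithms cancel, and we get $\sum_RD=O(\beta y(R))=O(\beta\eta k)$. Since $D$ is an $\ell_1$ metric, it is a nonnegative combination of cut metrics. Hence $\sum_HD=O(\beta k)$.

Let $y_w$ be the total $y$-length of the local arcs of a wire $w$. Put
\[
r_w=\beta(y_w+1)+\sum_{H_w}D,
\]
omitting the last term if $w$ is short. Then $\sum_wr_w=O(\beta k)$. We show that the ports of $w$ all get the same label with probability $1-O(r_w)$, and for this we may assume $r_w\le1$.

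If $w$ is short, the vectors of its ports agree coordinatewise within a factor $e^{r_w}$. Suppose $w$ is long, and let $f^-$ and $f^+$ be the coordinatewise minimum and maximum of the vectors at the stations of $H_w$. The norms of these vectors agree within a factor $e$. Summing along the connected graph $H_w$ gives $\|f^+-f^-\|=O(r_w)\|f^+\|$. By Property 4, each port $v$ of $w$ satisfies $e^{-r_w}f^-\le f_v\le e^{r_w}f^+$. In both cases Lemma \ref{lem:clocks} gives the desired probability.

Delete the $k_0$ wires whose ports get more than one label, and group the others by label. Wires that meet share a port, so the groups are vertex-disjoint. By \eqref{eq:cluster}, for fixed clocks the label of a uniformly random terminal has entropy at most
\[
\sum_{j\ge1}\frac{k_j}k\ln\frac k{k_j}+\frac{k_0}k\ln(2k)=O\Big(\frac{k_0}k\log n\Big).
\]
A uniformly random terminal and its label have the optimal joint distribution, and the terminal is independent of the clocks. So $I_\beta$ is at most the expectation of this entropy. Since $\E k_0=O(\beta k)$, we obtain \eqref{eq:info}.

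Taking $o=u$ shows that $\Psi(1)\le\ln(2k)$. Using the minimizer for $\beta$ as a candidate for $\beta/2$ gives
\[
\Psi(\beta/2)\le\Psi(\beta)+I_\beta/\beta\le\Psi(\beta)+O(\log n).
\]
After $O(\log\log n)$ halvings we reach a value $\beta$ with $I_\beta\le10^{-4}$ and $\Psi(\beta)=O(\rho)$. By Pinsker's inequality, its minimizer is within total variation $0.01$ of the product distribution. By Markov's inequality, two independent uniform terminals $u,o$ therefore satisfy $d(u,o)\le100\Psi(\beta)$ with probability at least $0.98$.

Choose a random wire with terminals $s,t$, and an independent terminal $o$. With probability at least $0.92$, all of $d(s,o)$, $d(o,t)$, $d(t,o)$ and $d(o,s)$ are $O(\rho)$. So at least half of the wires have the required trip.
\end{proof}

\subsection{Integral routing}

\begin{proof}[Proof of Lemma \ref{lem:route}]
Let $\sigma=1/(qN)$ and $c=\lceil C_1\log\log n/\log q\rceil$, where the constant $C_1$ is large in terms of $C_0$.

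\emph{Thinning the express arcs.}
Sample each arc of $H$ with probability $\sigma$. A channel has $c$ sampled owners with probability at most $p=(O(1)/q)^c$. For large $q_0$ and $C_1$, this is below any required power of $1/\omega$. Each such event shares variables with few others, so the Moser--Tardos algorithm avoids them all. Let $H'$ be its output.

In an independent sample, a directed cut with $j$ arcs retains between $\sigma j/2$ and $2\sigma j$ of them except with probability $2e^{-\sigma j/8}$. Each arc owns few channels, so the algorithm increases this probability by a factor of at most $e^{\sigma j/100}$. By cut counting, $H'$ contains a $\Theta(\sigma)$ fraction of every directed cut of $H$.

\emph{Choosing trips.}
Let $\theta=\log^{-6}n$. At any time, let $B_j$ be the set of arcs of $H'$ used by at least $j$ trips. Perform the following step $k$ times. Form $R$ by sampling each arc of $H'\setminus B_c$ with probability $\theta$. If $R$ satisfies the hypothesis of Lemma \ref{lem:frac} with $\eta=\sigma\theta$, then with probability $\sigma/(q\rho)$ add a trip drawn from that lemma.

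Conditioned on the past, a step uses a given arc of $H'$ with probability at most
\[
\theta\cdot\frac{\sigma}{q\rho}\cdot O\Big(\frac{\rho}{\sigma\theta k}\Big)=O\Big(\frac1{qk}\Big).
\]
It also uses at most an $O(\theta)$ fraction of any cut of $H'$, because the express arcs of its trip lie in $R$.

Let $\phi_j=\max(q^{-j/2},\log^{-4}n)$. We claim that with high probability $|B_j\cap X|\le\phi_j|X|$ at all times, for every representative cut $X$ of $H'$ and every $j\le c$. This is trivial for $j=0$. Stop the process at the first violation. An arc joins $B_{j+1}$ only when it is in $B_j$ and is used again. So the increments of $|B_{j+1}\cap X|$ are $O(\theta|X|)$, and their conditional means sum to $O(\phi_j|X|/q)\le\phi_{j+1}|X|/6$. By the martingale Chernoff bound, this quantity exceeds $\phi_{j+1}|X|$ with probability $e^{-\Omega(\phi_{j+1}/\theta)}=e^{-\Omega(\log^2n)}$. The claim follows.

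Since $\phi_c=\log^{-4}n$, the set $B_c$ always contains an $o(1)$ fraction of every cut of $H'$. As $H'$ is balanced, the same is true for directed cuts. By cut counting, with high probability every sample $R$ satisfies the hypothesis. So the expected number of trips is $\mu=\Theta(k\sigma/(q\rho))$.

\emph{Deleting trips.}
Delete every trip with a local arc that owns a channel also owned by local arcs of $c$ other trips. Conditioned on the past, a step uses a local owner of a given channel with probability $O(N\sigma/(qk))=O(1/(q^2k))$. The local arcs of one trip own few channels. Charge each offending set of $c+1$ trips to its earliest member. The expected number of deleted trips is then at most
\[
(c+1)\,\mu\,\omega^{O(1)}\big(O(1)/q^2\big)^c\le\mu/4.
\]
Also delete a trip if a later trip serves the same pair. A pair has $O(N)$ wires, so this deletes $O(\mu/(q^2\rho))$ trips in expectation.

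At least $\mu/2$ trips remain in expectation. A channel has fewer than $c$ owners in $H'$, each used by at most $c$ trips, and at most $c$ remaining trips use its local owners. By Property 1, the remaining trips give a routing with congestion $O(c^2)$.
\end{proof}

\subsection{Running time}\label{sec:time}

Apart from the two extremal choices discussed below, all steps take polynomial time. The minimax arguments in Lemmas \ref{lem:classes} and \ref{lem:frac} are linear programs over flows in layered graphs, with layers counting hops or local arcs. The sets in Lemma \ref{lem:dense} are found by minimum cuts. Splitting off with capacities reduces to maximum flow computations. The series in Lemma \ref{lem:links} can be truncated after $O(\log n)$ terms, which changes cut weights by less than $1$.

We do not compute optimal clusters or regions. We start with one cluster and with single vertices as regions, and improve them whenever a consequence of optimality fails. Besides connectivity of the clusters, there are two such consequences.

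The first is Lemma \ref{lem:iso}. It is needed only for explicit sets, namely the parts in Lemma \ref{lem:classes} and a minimum cut between stations in Lemma \ref{lem:links}. If it fails for one of them, its proof produces either a violation of \eqref{eq:cluster} or a partition with fewer regions.

The second is the feasibility of the linear program in Lemma \ref{lem:frac}. We choose its constants to allow twice the bound proved in \eqref{eq:info}. If it is infeasible, take its dual lengths $y$. Compute the minimizers for the $O(\log\log n)$ values of $\beta$ by matrix scaling, to inverse polynomial accuracy. For one of these values, \eqref{eq:info} fails by an inverse polynomial margin. The random labeling then violates \eqref{eq:cluster} by an inverse polynomial amount in expectation, so polynomially many samples find a violation.

After a violation of \eqref{eq:cluster} we replace the cluster by its groups. This increases the objective of Lemma \ref{lem:clusters}, so at least half of the wires always remain. It also deletes a wire or splits a cluster. Hence there are polynomially many improvements in total.

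For each choice of clusters and regions we make polynomially many independent runs. With high probability, either some run finds an improvement, or the best run routes a constant fraction of the expected number of pairs computed above.

\section{Lower Bounds}\label{sec:lower}

We reduce from ordinary directed routing. A \emph{hub} is a digraph with $m$ one-way pairs $(a_j,b_j)$. Its terminals are distinct, no edge enters an $a_j$, and no edge leaves a $b_j$.

\begin{lemma}\label{lem:product}
Given a hub on $n_0$ vertices and an integer $g\ge2$, one can construct in time $n_0^{O(g)}$ an instance of Sym-Dir-NDP with the following properties.
\begin{enumerate}
\item If all pairs of the hub can be routed with congestion $1$, integrally or fractionally, then so can all pairs of the instance.
\item If at most $m/g$ pairs of the hub can be routed with congestion $c$, then at most a $4c/g$ fraction of the pairs of the instance can.
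\end{enumerate}
\end{lemma}
\begin{proof}
Take a regular bipartite graph of degree at least $m$ and girth greater than $g$, on $n_0^{O(g)}$ vertices \cite{LU}. Let $\Gamma$ be the union of $m$ disjoint perfect matchings of it, colored $1,\dots,m$. Place a copy of the hub at each vertex $x$ of $\Gamma$. For each edge $e=xy$ of color $j$, create a symmetric pair $(s_e,t_e)$ of new vertices and the edges
\[
s_e\to a_j^x,\qquad b_j^x\to t_e,\qquad t_e\to a_j^y,\qquad b_j^y\to s_e.
\]
There are $m|V(\Gamma)|/2$ pairs. Routing all pairs in every copy proves the first claim.

For the second, take a routing with congestion $c$ and consider its $s_e$--$t_e$ paths. Each is a sequence of passes through copies of the hub. Every pass starts at some $a_j^x$, so there are at most $cm|V(\Gamma)|$ passes. Hence at most $cm|V(\Gamma)|/g$ paths have $g$ or more passes.

Any other path traces a closed walk with at most $g$ edges in $\Gamma$. By the girth condition, this walk at some point leaves a vertex $x$ along the edge by which it arrived. If that edge has color $j$, the pass goes from $a_j^x$ to $b_j^x$. In each copy such passes serve at most $m/g$ different pairs, each at most $c$ times. So there are at most $cm|V(\Gamma)|/g$ of these paths as well.
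\end{proof}

The next construction is a variant of the integrality gap example of \cite{CGKT}.

\begin{lemma}\label{lem:hub}
For $c\ge1$ and $g\ge2$ there is a hub on $(cg)^{O(c)}$ vertices whose $m$ pairs can all be routed fractionally with congestion $1$, while at most $m/g$ can be routed integrally with congestion $c$.
\end{lemma}
\begin{proof}
Let $\alpha=1/(g(c+1))$, $D=16(c+1)/\alpha$, $T=D(16/\alpha)^{c+2}$ and $M=D^2T$. For $a\in[D]$ and $\xi\in[M]^2$, the \emph{line} $(a,\xi)$ is a directed path with a private source, a private sink, and between them a vertex at each point $(t,\xi+t(a,a^2))$, for $t=1,\dots,T$. There are $m=DM^2$ lines. At each point of $[T]\times[2M]^2$, choose $c+1$ distinct values of $a$ at random, and merge the vertices of the corresponding lines at that point.

A path from the source of a line to its sink makes steps $(a',a'^2)$ whose average is $(a,a^2)$. By strict convexity, it is the line itself.

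Fix a set of at least $\alpha m$ lines. At least an $\alpha/8$ fraction of the $4M^2T$ points lie on at least $\alpha D/8=2(c+1)$ of them. At each such point, independently, $c+1$ lines of the set are merged with probability at least $(\alpha/16)^{c+1}$. The probability that this never happens is less than $2^{-m}$. So for some outcome, fewer than $\alpha m$ lines can be routed with congestion $c$.

Take $c+1$ copies of this graph that share their sources and sinks. Sending $1/(c+1)$ units along each line in each copy routes all pairs with congestion $1$. With congestion $c$, at most $(c+1)\alpha m=m/g$ pairs can be routed integrally.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Lemmas \ref{lem:product} and \ref{lem:hub} give instances on $(cg)^{O(cg)}$ vertices. For the first part, take $g=\Theta(\log n/(c\log\log n))$ and add isolated vertices as needed.

For the second part we use the theorem of Chuzhoy, Guruswami, Khanna and Talwar \cite{CGKT}. Let $c$ be at most a small constant times $\log n_0/\log\log n_0$. Under randomized quasi-polynomial time reductions, it is NP-hard to distinguish $n_0$-vertex directed instances in which all pairs can be routed disjointly from those in which only an $n_0^{-\Omega(1/c)}$ fraction can be routed with congestion $c$. Their theorem concerns edge congestion. Passing to the line digraph with private terminals gives a hub.

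Choose $\gamma'$ slightly larger than $\gamma$ and a small $\varepsilon'>0$. Let $c=(\log n_0)^{1-\varepsilon'}$ and $g=c^{1/\gamma'}/\log n_0$, both rounded to integers. Then $n_0^{-\Omega(1/c)}\le1/g$. Apply Lemma \ref{lem:product}, and pad the instance so that $\log n=\Theta(c^{1/\gamma'})$. The reduction takes quasi-polynomial time, and congestion $O((\log n)^\gamma)$ is at most $c$. The gap is
\[
\frac g{4c}=\Omega\big((\log n)^{1-\gamma'-\gamma'/(1-\varepsilon')}\big),
\]
which exceeds $(\log n)^{1-2\gamma-\varepsilon}$.
\end{proof}

\appendix
\section{Missing Proofs}\label{sec:missing}

We prove Lemma \ref{lem:channels}. We may assume $U\le M$. In this appendix, \emph{few} means $(M\log n)^{O(1)}$.

Let $R=\lceil C\log(Mn)\rceil$ for a large constant $C$, and let $T=R^4$. To \emph{resample} is to replace each unit flow by $T$ independent random paths from its decomposition, each of weight $1/T$. By the Chernoff bound, a load that was at most $\kappa\ge1$ becomes at most $(1+1/R)\kappa$, except with probability $e^{-\Omega(R^2)}$. We assume that this always holds.

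\begin{lemma}\label{lem:extreme}
Fix demands of total value at most $m$ in an acyclic multigraph with edge set $E$. Consider the polytope of edge load vectors of multiflows that meet these demands and obey given lower and upper bounds on each edge. Suppose all lower bounds are at least $\epsilon>0$. At an extreme point $x$, the edges strictly between their bounds have an undirected cycle space of dimension at most $(1+(m/\epsilon)\ln|E|)^2$.
\end{lemma}
\begin{proof}
Take a multiflow with loads $x$. Every edge carries an $\epsilon/m$ fraction of its total weight. So some $r\le1+(m/\epsilon)\ln|E|$ of its paths cover $E$.

Suppose that two of these paths, $P$ and $Q$, both contain $u$ and $v$. By acyclicity they contain them in the same order. We can divert a little of $P$ along $Q[u,v]$, or a little of $Q$ along $P[u,v]$. Thus $x$ can move a little in both directions along $P[u,v]-Q[u,v]$ while still meeting the demands. By convexity, the same holds for every vector in the span $Y$ of these differences.

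We claim that $Y$ has codimension at most $r^2$ in the cycle space. Take disjoint copies of the $r$ paths, and join each two by a rung at every common vertex. Every circulation lifts to this graph. Consecutive rungs between two paths bound a cycle that projects into $Y$. Modulo such cycles, a circulation uses only one rung for each two paths, and this proves the claim.

If the dimension in the statement exceeded $r^2$, some nonzero vector of $Y$ would be supported on edges strictly between their bounds. Then $x$ would not be extreme.
\end{proof}

\begin{lemma}\label{lem:dag}
Lemma \ref{lem:channels} holds when the graph is an acyclic multigraph and each flow is a path.
\end{lemma}
\begin{proof}
Replace each vertex $v$ by an edge $e_v=v^-v^+$, with paths starting and ending at nodes $v^+$. We perform two phases of $R$ rounds. In each round we move to an extreme point and resample. We keep a bound $\kappa$ on the loads of the flows, which starts at $U$ and is multiplied by $(1+1/R)^2$ in each round. So $\kappa=O(U)$ throughout.

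\emph{Phase 1: covering the support by tracks.}
In each round, restrict the graph to the support of the current load vector $x^0$. Put $p=1/(2T\kappa)$. Apply Lemma \ref{lem:extreme} with bounds $px^0\le x\le px^0+\kappa$. Then $x'=(x-px^0)/\kappa$ takes values in $[0,1]$ and is conserved except at the ends of the flows.

Consider the edges where $x'$ is fractional. Their cycle space has few dimensions, and only an end of a flow can meet exactly one of them. So all but few nodes meet zero or two of them. Declare $v$ \emph{exceptional} if $v^-$ or $v^+$ violates this or is an end of a flow.

Give an edge the value $0$, $1$ or $2$ according as $x'$ is $0$, fractional or $1$ on it. At both nodes of a non-exceptional vertex these values are conserved. Indeed, a fractional $e_v$ is matched by one fractional edge, and a full $e_v$ is matched by one full edge or two fractional edges.

An edge with value $0$ carries at most $p\kappa=1/(2T)$. So resampling removes it from the support with probability at least $1/2$. Hence, with high probability, every edge of the final support had a positive value in at least half of the rounds.

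Let $X$ be the set of vertices that were ever exceptional. It has few elements. Twice the average of the $R$ value vectors is conserved outside $X$, is at most $4$ everywhere, and is at least $1$ on the final support. By flow integrality there is an integer vector $z$ with these three properties. Replace each original edge $e$ by $z(e)$ parallel \emph{tracks}, and put its flow on one of them. A vertex outside $X$ now has equally many incoming and outgoing tracks, at most four of each.

\emph{Phase 2: pairing the tracks.}
Replace each vertex outside $X$ by \emph{transitions}, one edge from each incoming track to each outgoing track. In the course of this phase a vertex may become \emph{settled}. It then keeps only a perfect matching of its transitions.

In each round let $p=1/(24T)$. Add dummy flow so that every track carries exactly $\kappa+4p$ and every transition carries at least $p$. This is possible because a nonnegative square matrix can be increased to make all its row and column sums equal to any common upper bound on them. The dummy flow consists of paths between vertices of $X$, and its total value is few. We treat these paths as additional demands.

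Apply Lemma \ref{lem:extreme} with lower bound $p$ and no upper bound on the transitions. Fix the loads of all other edges, and delete those with load zero. At all but few unsettled vertices, the transitions with load above $p$ form a forest. After subtracting $p$, their loads have equal positive row and column sums. Considering a leaf shows that this forest is a perfect matching. The other transitions carry at most $12p=1/(2T)$ in total.

Discard the dummy flow and resample. With probability at least $1/2$, all paths through such a vertex follow its matching, and we settle it. So after $R$ rounds, with high probability only few vertices remain unsettled. Add them to $X$.

\emph{Channels.}
The matchings join the tracks into \emph{lanes} that start and end in $X$. There are few lanes, and every path is a concatenation of whole lanes. Create a channel for each lane, used by the paths along it. Create a channel for each vertex of $X$, used by the paths that enter it. A vertex of $X$ is assigned its own channel, and any other vertex is assigned its at most four lanes. Every channel has load at most $\kappa$.
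\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:channels}]
We reduce to Lemma \ref{lem:dag} by splitting each vertex into at most two copies and deleting few edges.

\emph{Shortest paths.}
Reroute the flows to minimize their total number of edges, subject to at most $2U$ entering each vertex. Let $y_v\ge0$ be optimal dual prices. All flow paths are shortest paths for the lengths $\ell(uv)=1+y_v$. Let $d$ be the corresponding distance. The optimum equals the sum of the $M$ distances minus $2U\sum_vy_v$, and it is nonnegative. The original flows show that the sum of the distances is at most $Mn+U\sum_vy_v$. Hence $\sum_vy_v\le Mn$.

Resample, and regard the $MT$ resulting paths as unit flows, each with its own copies of its edges. They enter each vertex at most $4UT$ times. Let $t_P(v)$ be the distance to $v$ along a path $P$. The \emph{offset} of $P$ and $Q$ at a common vertex $v$ is $t_P(v)-t_Q(v)$.

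\emph{Splitting vertices.}
For every three paths with a common vertex, fix one such vertex $v_0$ and call their offsets at $v_0$ \emph{special} numbers. Let $v$ be any common vertex of the three. Two of them visit $v$ and $v_0$ in the same order. As they are shortest paths, their offset at $v$ equals their offset at $v_0$.

At each vertex, join two paths through it if their offset there is special. This graph has no independent set of size three, so it has at most two components. Give each component its own copy of the vertex. Let $G'$ be the resulting union of paths.

\emph{Offsets along cycles.}
For $h$ a power of two, an \emph{$h$-cycle} is a directed cycle of $G'$ with length in $[h,2h)$. Only $O(\log(Mn))$ values of $h$ occur. If $P$ meets an $h$-cycle $K$, let $t_P(K)$ be the value of $t_P$ at one common vertex. Its values at the other common vertices are within $2h$ of this. The offset of $P$ and $Q$ at $K$ is $t_P(K)-t_Q(K)$.

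For every three paths that meet a common $h$-cycle, fix one such cycle $K_0$ and call their offsets at $K_0$ \emph{$h$-special}. Let $K$ be any $h$-cycle met by the three. For two of them, $t_P(K)-t_P(K_0)$ has the same sign, say nonnegative. Both differences then lie in $[d(K_0,K),\,d(K_0,K)+4h]$. So the offset of these two paths at $K$ is within $4h$ of an $h$-special number.

Now fix an $h$-cycle $K$. Join two paths that meet $K$ if their offset at $K$ is within $4h$ of a special or $h$-special number. This graph is connected, because the paths through one vertex of $G'$ are connected by special offsets, and consecutive vertices of $K$ share a path. It has no independent set of size three, so its diameter is at most $3$. Therefore every offset at $K$ is within $12h$ of the set $\Sigma_h$ of sums of at most three special or $h$-special numbers. The set $\Sigma_h$ has few elements.

\emph{A small feedback set.}
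Let $\varphi_P(v)$ be the distance $d$ from the start of $P$ to $v$. For an edge $uv$ with $\varphi_P(u)$ finite, define the slack
\[
s_P(uv)=\ell(uv)+\varphi_P(u)-\varphi_P(v)\ge0.
\]
Along a path $Q$, the slacks are the increments of the nondecreasing function $t_Q-\varphi_P$. Suppose that an edge of $Q$ lies on an $h$-cycle met by $P$. Then the values of this function at both ends of the edge are within $16h$ of one element of $\Sigma_h$. So for fixed $P$, $Q$ and $h$, all such edges have total slack at most $32h|\Sigma_h|$.

Give each edge $e$ the weight $\sum s_P(e)/h$, where the sum is over the pairs $(P,h)$ such that $e$ lies on an $h$-cycle met by $P$. The total weight is few. The slacks around a cycle add up to its length, so every cycle has weight at least $1$. Hence we can delete few edges to make $G'$ acyclic.

The deletions cut the paths into few subpaths. Apply Lemma \ref{lem:dag} to them, with load bound $4UT$. For each head of a deleted edge create one more channel, used by the paths that enter it along a deleted edge. Assign to each original vertex the channels of its at most two copies. Finally, each original flow picks one of its $T$ paths at random and replaces its subpaths as in Lemma \ref{lem:dag}. Every channel has expected load $O(UT)/T=O(U)$.
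\end{proof}

\end{document}
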